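\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Di}{\mathbb{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\UE}{\mathcal{UE}}
\newcommand{\COB}{\mathcal{COB}}
\begin{document}

\title{Connectivity Properties for Uniquely Ergodic and Cobounded Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if the sphere of projective measured foliations on a surface has dimension $2n+1\geq 3$, then the uniquely ergodic foliations and the cobounded foliations form $(n-1)$-connected, locally $(n-1)$-connected subsets. In particular, both sets are path connected for every such surface. As applications we prove that the Morse boundary of the mapping class group is $(n-1)$-connected and contains compact sets of dimension at least $n$.
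\end{abstract}

\tableofcontents

\section{Introduction and Statement of Main Results}

Let $S$ be an oriented surface of genus $g$ with $p$ punctures, equipped with a complete hyperbolic metric of finite area. Throughout, we put
$$n=3g-4+p \qquad\text{and assume}\qquad n\geq 1.$$
The space $\PML$ of projective classes of compactly supported measured laminations, or equivalently of measured foliations, is a piecewise linear (PL) sphere of dimension $2n+1$. A PL triangulation gives it a path metric $d_{PL}$, well defined up to bi-Lipschitz equivalence.

A point $\lambda\in\PML$ is \emph{filling} if its support is minimal and crosses every simple closed geodesic. The supports of filling points, with the quotient topology, form the \emph{ending lamination space} $\EL$. A filling point is \emph{uniquely ergodic} if its support carries only one measure up to scale. We write $\UE\subset\PML$ for the set of these points.

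Fix a point $x_0$ of the Teichm\"uller space $\T$. Each $\lambda\in\PML$ determines a Teichm\"uller ray $r_\lambda$ from $x_0$, along which $\lambda$ is contracted. Let $\COB_\epsilon$ be the compact set of those $\lambda$ for which no surface on $r_\lambda$ has a closed geodesic shorter than $\epsilon$. The points of $\COB=\bigcup_{\epsilon>0}\COB_\epsilon$ are called \emph{cobounded}. The invariant laminations of pseudo-Anosov maps are examples, and $\COB\subset\UE$ by Masur's criterion \cite{Ma}.

For each simple closed curve $\gamma$, both sets miss the hypersurface $\{i(\gamma,\cdot)=0\}$. These hypersurfaces are dense, so even the existence of a nonconstant path in $\UE$ is not evident. We prove the following.

\begin{theorem}\label{main}
Let $0\leq j\leq n-1$.
\begin{enumerate}
\item Every set $\mathcal A$ with $\COB\subset\mathcal A\subset\UE$ is $(n-1)$-connected and locally $(n-1)$-connected.
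\item For each $\epsilon>0$ there is $\epsilon'>0$ such that every continuous map $\Sp^j\to\COB_\epsilon$ extends to a continuous map $\Di^{j+1}\to\COB_{\epsilon'}$. Any two points of $\COB_\epsilon$ are joined by a path in $\COB_{\epsilon'}$ that is H\"older for $d_{PL}$.
\item Every continuous map from a finite complex of dimension at most $n$ to $\EL$ is a uniform limit in $\EL$ of $d_{PL}$-H\"older maps, each with image in some $\COB_\epsilon$.
\end{enumerate}
\end{theorem}

The closest earlier result is due to Chaika and Hensel \cite{CH}. They proved that $\UE$ and $\COB$ are path connected and locally path connected when $S$ is closed of genus at least $5$, or has genus at least $2$ and a puncture. This left open the closed surfaces of genus $2$, $3$ and $4$, the punctured tori and the punctured spheres. Theorem \ref{main} settles all of these cases. (For $n=0$ both sets are totally disconnected.) To our knowledge, simple connectivity of $\UE$ or $\COB$ was not known for any surface.

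More was known for the larger space $\EL$. Leininger and Schleimer \cite{LS} proved its connectivity for most surfaces. Gabai \cite{G1,G2} proved that it is $(n-1)$-connected and locally $(n-1)$-connected, and Wright \cite{Wr} proved that it is linearly connected. The paths and disks provided by those theorems are not known to consist of uniquely ergodic laminations.

The final section contains two applications. The Morse boundary of the mapping class group is $(n-1)$-connected, and $\dim\COB_\epsilon\geq n$ for small $\epsilon$. For punctured spheres we show that both the degree of connectivity and the dimension bound are sharp. We do not claim sharpness in positive genus.

\subsection{Sketch of Proof}

Our construction resembles an argument of Frankel \cite{Fr}. Given a Teichm\"uller geodesic that is often in the thick part, he uses the pigeonhole principle to find a finite list of words that occur along it at a linear rate. Each word contracts a Hilbert metric, whether or not singularities collide. We proceed in the opposite direction: we first produce a finite list of words, and then build whole disks of rays out of them.

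For us a word is a map of a simplex into the thick part $X$ of $\T$. A compactness argument, similar to one of Bestvina and Mess \cite{BM} for hyperbolic groups, gives a finite list of words. From their translates we assemble a self-map $P$ of the $n$-skeleton of $X$. It moves each point a bounded distance, and strictly farther from a base curve in the curve graph. The iterates of $P$ converge to a continuous map into $\COB$, and contraction of Hilbert metrics shows that this map is H\"older.

The compactness argument requires that spheres in $X$ can be filled away from horoballs of the curve graph. We deduce this from a statement about closed sets of laminations (Proposition \ref{avoid}). Its proof borrows two devices from Gabai \cite{G2}: markers, and pushing a disk off $\{i(\gamma,\cdot)=0\}$ by lowering the weight of $\gamma$. We replace his infinite sequence of pushes by the choice of a minimal counterexample.

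\section{Laminations, Teichm\"uller Space, and the Curve Graph}

All laminations are compact geodesic laminations, and a \emph{curve} is a simple closed geodesic. Two laminations \emph{cross} if they have a transverse intersection. A minimal lamination that is not a curve is \emph{irrational}. We use the following facts; see \cite{CEG,PH}.

\begin{itemize}
\item[(L1)] A lamination consists of finitely many minimal sublaminations and finitely many isolated leaves. The laminations form a compact space in the Hausdorff topology. If $\lambda_i\to\lambda$ in $\PML$, then every Hausdorff limit of the supports of the $\lambda_i$ contains the support of $\lambda$.
\item[(L2)] An irrational minimal lamination $l$ fills a subsurface $Y(l)$ with geodesic boundary. A geodesic arc that enters $Y(l)$ from its boundary and later returns to its boundary crosses $l$. In particular, a minimal lamination that crosses $\partial Y(l)$ crosses $l$.
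\end{itemize}

We call $l$ \emph{filling} if $Y(l)=S$. In that case it crosses every other minimal lamination. The \emph{frame} of an irrational $l$ is the set of boundary curves of $Y(l)$, and the frame of a curve is the curve itself. By (L2), if $l$ and $m$ do not cross, then the frame of $l$ crosses neither $m$ nor the frame of $m$.

Let $\C$ be the curve graph, with distance $d$. Let $G$ be a torsion-free subgroup of finite index in the mapping class group. Let $\pi:\T\to\C$ assign to each surface a shortest curve, chosen $G$-equivariantly. Compact sets have finite image under $\pi$. For $\lambda\in\PML$, let $\bar\lambda$ be its support if $\lambda$ is filling, and otherwise a frame curve of one of its components.

\begin{itemize}
\item[(T1)] $\C$ is Gromov hyperbolic and $\pi$ is coarsely Lipschitz. The images of Teichm\"uller geodesics are unparametrized quasigeodesics with uniform constants \cite{MM}.
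\item[(T2)] $\partial\C=\EL$. If $\lambda_i\to\lambda$ and $\lambda$ is filling, then $\bar\lambda_i\to\bar\lambda$ in $\C\cup\partial\C$. Conversely, if $\bar\lambda_i\to l\in\partial\C$, then every accumulation point of $(\lambda_i)$ is supported on $l$. If $\lambda$ is filling, then $\pi r_\lambda(t)\to\bar\lambda$. Otherwise $\pi r_\lambda(t)$ eventually stays within a uniform distance of $\bar\lambda$. This holds for rays from any base point \cite{Kl,MM}.
\item[(T3)] If $\lambda\in\COB_\epsilon$, then $\pi r_\lambda$ is a parametrized quasigeodesic with constants depending only on $\epsilon$. Conversely, suppose that $x_0,x_1,x_2,\dots$ lie in a fixed thick part of $\T$, that consecutive points are at distance at most $N$, and that $d(\pi x_i,\pi x_j)\geq |i-j|/N-N$. Then $\pi x_j$ converges to the support of a point of $\COB_\epsilon$, where $\epsilon=\epsilon(N)$ \cite{Ha,KL}.
\item[(T4)] For small $\epsilon_0$, the $\epsilon_0$-thick part $X\subset\T$ has a $G$-invariant triangulation with finite quotient. There is an equivariant retraction $\rho:\T\to X$ with $d(\pi\rho(y),\pi y)\leq1$ \cite{JW}.
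\end{itemize}

The retraction in (T4) is obtained by lengthening all curves shorter than $2\epsilon_0$ at unit rate. A shortest curve therefore remains shortest, which gives the stated bound. We give $X$ and its skeleta $X^{(k)}$ their simplicial path metrics, and take $x_0$ to be a vertex. By (T2), $\UE$ has the same topology as a subset of $\PML$ and as a subset of $\partial\C$.

Given a base curve $o$, write $(u|v)_o$ for the Gromov product on $\C\cup\partial\C$. Put
$$h(u)=d(o,u),\qquad \omega(u,v)=e^{-a(u|v)_o}.$$
We apply these functions to points of $\T$ through $\pi$. Note that $\omega(y,y)=e^{-ah(y)}$ for $y\in\T$. We fix $a>0$ small enough that $\omega(u_0,u_k)\leq C\sum_i\omega(u_i,u_{i+1})$ for all chains. Then $\omega$ is comparable to a metric on $\partial\C$ \cite[III.H.3]{BH}.

By (T1), if $z$ lies on the Teichm\"uller geodesic from $x$ to $y$, then $\omega(x,z)\leq C\omega(x,y)$. So if a sphere in $\T$ is joined to one of its points by Teichm\"uller geodesics, the $\omega$-diameter grows by a bounded factor. We refer to this as \emph{coning}.

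\section{Closed Families of Minimal Laminations}

A sequence of minimal laminations $l_i$ \emph{accumulates on} a minimal lamination $l$ if some lifted leaf of $l$ in $\mathbb H^2$ is a limit of lifted leaves of the $l_i$. By minimality, the same is then true of every lifted leaf of $l$. By (L1), every sequence has a subsequence that accumulates on some $l$. If $l_i$ and $m_i$ do not cross, and accumulate on $l$ and $m$, then $l$ and $m$ do not cross.

\begin{definition}
A \emph{box} is the set of geodesics of $\mathbb H^2$ joining $I$ to $I'$, where $I,I'$ are open arcs of $\partial\mathbb H^2$ with disjoint closures. A minimal lamination \emph{marks} a box if one of its leaves has three distinct lifts in the box.
\end{definition}

\begin{lemma}\label{marks}
Let $l$ be a minimal lamination and $B$ a box.
\begin{enumerate}
\item If $l$ is irrational and has a lifted leaf in $B$, then $l$ marks $B$.
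\item If $l$ marks $B$ and $l_i$ accumulates on $l$, then $l_i$ marks $B$ for large $i$.
\item If $l$ is irrational and a curve of its frame marks $B$, then $l$ marks $B$.
\end{enumerate}
\end{lemma}

Proof: The first claim holds because the lifts of one leaf are dense among the lifted leaves of $l$, none of which is isolated. For the second, approximate one of the three lifts and apply the deck transformations taking it to the other two.

For the third, the three lifts of the frame curve are nested. The middle one, $c$, bounds a lift of $Y(l)$. Let $c'$ be the one of the other two lying on that side of $c$. The common perpendicular from $c$ to $c'$ enters this lift of $Y(l)$ and returns to its boundary, so by (L2) it crosses a lifted leaf of $l$. That leaf is disjoint from $c$ and $c'$ and separates them. Hence it lies in $B$. $\Box$

\begin{definition}
A set $\LL$ of minimal laminations is \emph{admissible} if
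\begin{itemize}
\item it contains every minimal lamination on which a sequence of its members accumulates,
\item it contains the frames of its members, and
\item at most one of its members is filling.
\end{itemize}
A curve in $\LL$ is \emph{removable} if no sequence of other members accumulates on it, and it is not in the frame of an irrational member.
\end{definition}

\begin{lemma}\label{baire}
Let $\LL$ be admissible, with a non-filling member and no removable curve. Then there are a curve $\gamma\in\LL$ and a box $B'$, marked by some member but not by $\gamma$, with the following property: if $m\in\LL$ marks $B'$ and $m'\in\LL$ does not cross $m$, then $m'$ does not cross $\gamma$.
\end{lemma}

Proof: Call a box \emph{marked} if some member marks it. Call a member \emph{flexible} if every box containing one of its lifted leaves is marked.

STEP 1: If a member $m$ marks $B$, then $B$ is marked by a flexible member that crosses every curve crossed by $m$.

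Irrational members are flexible. So is a curve on which other members accumulate. Indeed, let $c$ be a lift of it, with stabilizer generated by $\tau$. If $L\neq c$ is a geodesic close to $c$, then $L,\tau L,\tau^2L$ are distinct and close to $c$. Since no curve is removable, a member that is not flexible lies in the frame of an irrational member. Now apply Lemma \ref{marks}(3) and (L2).

STEP 2: There are an irrational $l\in\LL$, a curve $\gamma$ in its frame, and a box $B$ containing a lifted leaf of $l$, such that no member marking $B$ crosses $\gamma$.

Suppose not, and list all curves as $\gamma_1,\gamma_2,\dots$. We construct marked boxes $B_1\supset B_2\supset\cdots$. By the proof of Step 1 there is a flexible non-filling member. Let $B_1$ be a box around one of its lifted leaves. If $\LL$ has a filling member, choose $B_1$ so small that all its geodesics cross one lifted leaf of that member.

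Suppose $B_i$ is given. If it contains a lifted leaf of an irrational member with $\gamma_i$ in its frame, then by assumption some member marks $B_i$ and crosses $\gamma_i$. By Step 1 we may take this member to be flexible. Each of its leaves crosses $\gamma_i$. So there is a marked box $B_i^*\subset B_i$ all of whose geodesics cross a lift of $\gamma_i$. If $B_i$ contains no such leaf, put $B_i^*=B_i$.

By Step 1, $B_i^*$ contains two distinct lifts $L$ and $\tau_iL$ of a leaf of a flexible member. Let $B_{i+1}$ be a box around $L$, of diameter less than $2^{-i}$, such that $\overline{B_{i+1}}$ and $\tau_i\overline{B_{i+1}}$ are disjoint subsets of $B_i^*$. It is marked.

The boxes shrink to a geodesic $L_\infty$, which is a lifted leaf of a Hausdorff limit of members. The translates $\tau_iL_\infty$ differ from $L_\infty$ and converge to it. So $L_\infty$ is neither isolated nor a lift of a curve. By (L1) it is a lifted leaf of an irrational minimal lamination $l$, and $l\in\LL$ by admissibility. By the choice of $B_1$, $l$ is not filling. Hence some $\gamma_i$ is in its frame. But then $L_\infty\in B_i^*$ crosses a lift of $\gamma_i$, a contradiction.

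STEP 3: Every sufficiently small box $B'$ around a lifted leaf of $l$ has the required properties.

Such a box is marked by $l$ and contains no lift of $\gamma$. Suppose the last property fails for arbitrarily small boxes. Then there are members $m_i$ accumulating on $l$, and members $m_i'$ that cross $\gamma$ but not $m_i$. By (L2), $m_i'$ crosses $l$. Along a subsequence, the leaves of $m_i'$ through the crossing points converge to a geodesic through a point of $l$. This geodesic is not transverse to $l$, since otherwise $m_i'$ would cross $m_i$ for large $i$. So $m_i'$ accumulates on $l$. By Lemma \ref{marks}, $m_i'$ marks $B$ for large $i$, which contradicts Step 2. $\Box$

Let $\sigma$ be a multicurve, possibly empty, and let $\LL$ be an admissible set whose members are disjoint from $\sigma$. Let $O(\sigma,\LL)$ be the set of $\lambda\in\PML$ whose support contains $\sigma$ and has all its other components in $\LL$. If $\LL'\subset\LL$ is admissible, then $O(\sigma,\LL')$ is closed in $O(\sigma,\LL)$ by (L1). Likewise $O(\emptyset,\LL)$ is closed in $\PML$.

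\begin{proposition}\label{avoid}
Let $M\subset\PML$ be an open set that contains $O(\sigma,\LL)$ as a closed subset, and let $0\leq j\leq n-1$. If a map $f:\Sp^j\to M\setminus O(\sigma,\LL)$ extends over $\Di^{j+1}$ in $M$, then it extends over $\Di^{j+1}$ in $M\setminus O(\sigma,\LL)$.
\end{proposition}

Proof: We use downward induction on the number of curves in $\sigma$, which is at most $n+1$. Suppose $f$ is a counterexample. Consider the admissible subsets $\LL'\subset\LL$ for which $f$ does not extend in $M\setminus O(\sigma,\LL')$. The intersection of a chain of such subsets is again one. Indeed, a compact disk that misses the intersection of a chain of closed sets misses one of them. By Zorn's lemma we may assume that $\LL$ is minimal.

Suppose $\LL$ has no non-filling member, as happens when $\sigma$ has $n+1$ curves. Then $O(\sigma,\LL)$ consists of measures on a single lamination. A lamination has at most $n+1$ independent transverse measures \cite{Pa}, so this set lies in a polyhedron of dimension at most $n$. Since $(j+1)+n<2n+1$, general position gives a contradiction.

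Otherwise we will choose a proper admissible subset $\LL'\subset\LL$, and put
$$M'=M\setminus O(\sigma,\LL'),\qquad O'=O(\sigma,\LL)\setminus O(\sigma,\LL').$$
Then $M'$ is open and $O'$ is closed in $M'$. By minimality, $f$ has an extension $F:\Di^{j+1}\to M'$. To reach a contradiction it suffices to find one that also misses $O'$.

Case 1: $\LL$ has a removable curve $\gamma$. Put $\LL'=\LL\setminus\{\gamma\}$, and let $\LL''$ be the set of members of $\LL'$ that do not cross $\gamma$. Both sets are admissible, and $O'=O(\sigma\cup\gamma,\LL'')$. The inductive hypothesis, applied in $M'$, gives the extension.

Case 2: $\LL$ has no removable curve. Take $\gamma$ and $B'$ from Lemma \ref{baire}. Let $\LL'$ be the set of members that do not mark $B'$. It is admissible by Lemma \ref{marks}, and it contains $\gamma$. The set $O'$ consists of those $\lambda\in O(\sigma,\LL)$ with a component marking $B'$. By Lemma \ref{baire}, no such $\lambda$ crosses $\gamma$. It follows that $\lambda$ remains in $O'$ when the weight of $\gamma$ is changed to any number in $[0,\infty)$. Also $\gamma\notin O'$.

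Extend $\gamma$ to a pants decomposition. Dehn--Thurston coordinates \cite{PH} give a homogeneous homeomorphism $\ML\cup\{0\}\cong(\rr^2/\pm1)^{n+1}$. Doubling angles in each factor, we obtain coordinates $(w,v)\in\rr\times\rr^{2n+1}$ with the following property. On laminations not crossing $\gamma$, the coordinate $w$ is the weight of $\gamma$, and $v$ does not depend on this weight. In the chart $(t,b)=(w/|v|,v/|v|)\in\rr\times\Sp^{2n}$ of $\PML$, we therefore have
$$O'=[0,\infty)\times Z\qquad\text{for some }Z\subset\Sp^{2n}.$$

The set $F^{-1}(O')$ is compact and lies in the interior of the disk. For $z$ in this set, the segment from $F(z)=(t,b)$ to $(0,b)$ lies in $O'\subset M'$. So there are $\eta>0$ and a neighborhood $N$ of $F^{-1}(O')$, in the interior of the disk, on which $t>-\eta$ and the segment from $(t,b)$ to $(-\eta,b)$ lies in $M'$. Choose a continuous $\chi:\Di^{j+1}\to[0,1]$, supported in $N$ and equal to $1$ on $F^{-1}(O')$. On $N$, replace $F$ by
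$$F'=\big((1-\chi)t-\chi\eta,\ b\big).$$
We have only decreased $t$, so $F'(z)\in O'$ would imply $F(z)\in O'$. But in that case $F'(z)=(-\eta,b)\notin O'$. Thus $F'$ misses $O'$. $\Box$

Taking $\sigma=\emptyset$ and $M=\PML$ gives:

\begin{corollary}\label{complement}
If $\LL$ is admissible and $0\leq j\leq n-1$, then every map $\Sp^j\to\PML\setminus O(\emptyset,\LL)$ extends over $\Di^{j+1}$ in the same set.
\end{corollary}

\section{Filling Spheres Away from Quasiconvex Sets}

\begin{definition}
Let $k\geq1$. Property $(F_k)$ holds if for all $\kappa$ and $R$ there is $c$ such that the following is true. Let $A\subset\C$ be a nonempty $\kappa$-quasiconvex set of curves with at most one limit point in $\partial\C$, and let $0\leq j<k$. Then every map $f:\Sp^j\to X$ with $d(\pi f,A)>c$ everywhere extends to a map $F:\Di^{j+1}\to X$ with $d(\pi F,A)>R$ everywhere.
\end{definition}

\begin{proposition}\label{Fn}
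Property $(F_n)$ holds.
\end{proposition}

Proof: In this proof the rays $r_\lambda$ start at a point $y_0$ with $\pi y_0\in A$. Put
$$\delta_\lambda(t)=d(\pi r_\lambda(t),A),\qquad D(\lambda)=\sup_t\delta_\lambda(t).$$
By (T1), (T2) and quasiconvexity, there is an integer $c_1=c_1(\kappa)$ such that:
\begin{itemize}
\item[(a)] $\delta_\lambda(s)\leq\delta_\lambda(t)+c_1$ whenever $s\leq t$.
\item[(b)] For fixed $t$ and all $\mu$ close to $\lambda$, we have $\delta_\mu(t)\geq\delta_\lambda(t)-c_1$.
\item[(c)] If $\lambda$ is not filling, then $|D(\lambda)-d(\gamma,A)|\leq c_1$ for each frame curve $\gamma$ of each component. If $\lambda$ is filling, then $D(\lambda)\leq c_1$ when $\bar\lambda$ is the limit point of $A$, and $D(\lambda)=\infty$ otherwise.
\end{itemize}

Let $\LL_0$ be the set of minimal laminations on which a sequence from $A$ accumulates. It is closed under accumulation. It contains $A$, and by (T2) and (L1) it contains the limit point of $A$, if there is one.

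Suppose $\alpha_i\in A$ accumulates on $l$, and let $\mu$ be an accumulation point of $(\alpha_i)$ in $\PML$. Then $\mu$ does not cross $l$, and $D(\mu)\leq2c_1$ by (b) and (c). So either $l$ is the limit point of $A$, or $l$ is non-filling and its frame lies within $3c_1+1$ of $A$.

Define $\LL_{r+1}$ to be the set of minimal laminations that do not cross at least one member of $\LL_r$. By induction, $\LL_r$ is admissible for $r\geq1$. It contains all curves within $r$ of $A$, and the frames of its members lie within $r+3c_1+1$ of $A$. If $l\notin\LL_r$, then no curve of its frame belongs to $\LL_{r-1}$. For $E=O(\emptyset,\LL_r)$, (c) now gives
$$D\leq r+4c_1+1\ \text{ on }E,\qquad D\geq r-c_1\ \text{ off }E.$$

We may assume $R$ is a positive integer. Take $r=R+3c_1+2$ and $c=r+4c_1+1$. Polar coordinates about $y_0$ give $f(u)=r_{\lambda(u)}(t(u))$, with $\lambda$ and $t$ continuous. Since $D(\lambda(u))>c$, the map $\lambda$ misses $E$. By Corollary \ref{complement} it extends to a map $\lambda:\Di^{j+1}\to\PML\setminus E$.

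By (a), (b) and compactness, there is $t_*\geq\max t(u)$ with $\delta_{\lambda(z)}(t_*)\geq r-3c_1=R+2$ for all $z$. Move $f$ outward along the rays to radius $t_*$, and cap it off by $z\mapsto r_{\lambda(z)}(t_*)$. By (a), the resulting disk projects at distance at least $R+2$ from $A$. Compose it with $\rho$. $\Box$

\section{A Finite List of Words}

In this section we assume $(F_k)$. The main theorem uses only $k=n$; other values will be needed in the last section. We first show that a given sphere needs only finitely many fillings, whichever ball of $\C$ is to be avoided.

Hyperbolicity gives a constant $\delta$ such that, for every curve $o$ and every $w$ on a geodesic $[u,v]$ of $\C$,
\begin{equation}\label{fourpoint}
d(o,w)\leq\max\{d(o,u),d(o,v)\}-\min\{d(u,w),d(w,v)\}+2\delta.
\end{equation}

\begin{proposition}\label{finite}
There is an integer $c$ with the following property. Each PL map $f:\Sp^j\to X^{(k)}$, $0\leq j<k$, has a finite set $\mathcal W(f)$ of PL extensions $\Di^{j+1}\to X^{(k)}$ such that, whenever a curve $o$ and an integer $r$ satisfy $d(o,\pi f)>r+c$ everywhere, some $F\in\mathcal W(f)$ satisfies $d(o,\pi F)>r$ everywhere.
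\end{proposition}

Proof: Any extension of $f$ into $X$ can be made PL and pushed into $X^{(k)}$, relative to the boundary, changing $\pi$ by a uniformly bounded amount. So $(F_k)$ gives $c$ such that, if $A$ is $(2\delta+1)$-quasiconvex with at most one limit point and $d(\pi f,A)>c$, then some PL extension into $X^{(k)}$ has projection disjoint from $A$.

The projection of an extension is a finite set of curves, so only countably many projections occur. Choose extensions $F_1,F_2,\dots$ realizing all of them. If the proposition fails for $f$, there are $o_i$ and $r_i$ such that $b_i=d(o_i,\cdot)-r_i$ exceeds $c$ on the projection of $f$, but is at most $0$ somewhere on the projection of each of $F_1,\dots,F_i$.

The functions $b_i$ are integer valued and $1$-Lipschitz, and they change sign on the projection of $F_1$. So a subsequence converges pointwise to a function $b$. The set $A=\{b\leq0\}$ meets the projection of every $F_i$, and $d(\pi f,A)>c$.

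Inequality \eqref{fourpoint} holds with $b$ in place of $d(o,\cdot)$. Hence $A$ is $(2\delta+1)$-quasiconvex. If $A$ had two limit points, geodesics between points of $A$ tending to them would pass through a fixed bounded set. By \eqref{fourpoint}, $b$ would be unbounded below on that set, which is impossible. So some extension has projection disjoint from $A$, a contradiction. $\Box$

\begin{proposition}\label{push}
There is $L\geq2$ such that, for every base curve $o$, there is an $L$-Lipschitz map $P:X^{(k)}\to X^{(k)}$ that moves points at most $L$ and satisfies $h(Px)\geq h(x)+1$ for all $x$.
\end{proposition}

Proof: Let the integer $c_0$ bound the diameters of the projections of closed simplices. Put $R_k=c_0+1$ and $R_j=R_{j+1}+c+c_0$. Choose a vertex $v_\Delta$ in each simplex $\Delta$, and fix representatives of the finitely many $G$-orbits of simplices. We define $P$ by induction on skeleta so that:
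\begin{itemize}
\item[(i)] $h(Px)>h(v_\Delta)+R_j$ for every $x$ in a $j$-simplex $\Delta$;
\item[(ii)] if $\Delta=\phi\Delta_0$, with $\phi\in G$ and $\Delta_0$ a representative, then $\phi^{-1}P\phi|_{\Delta_0}$ belongs to a finite list of PL maps that does not depend on $o$.
\end{itemize}

For each representative vertex $v$, choose vertices $w_+,w_-$ whose projections lie far out in the two directions of a pseudo-Anosov axis in $\C$. By \eqref{fourpoint}, if they are far enough out, then every curve $o'$ satisfies $d(o',\pi w)>d(o',\pi v)+R_0$ for at least one $w\in\{w_+,w_-\}$. Apply this to $o'=\phi^{-1}o$, and put $P(\phi v)=\phi w$.

Now let $\Delta=\phi\Delta_0$ have dimension $j+1$. By (ii), $f=\phi^{-1}P\phi|_{\partial\Delta_0}$ is one of finitely many maps. By (i), we have $h\circ P>h(v_\Delta)+R_{j+1}+c$ on $\partial\Delta$. Apply Proposition \ref{finite} with the curve $\phi^{-1}o$ and $r=h(v_\Delta)+R_{j+1}$. It gives $F\in\mathcal W(f)$ such that $P|_\Delta=\phi F\phi^{-1}$ satisfies (i) and (ii).

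Property (ii) gives the constant $L$, and property (i) gives the inequality. $\Box$

\begin{corollary}\label{limit}
For each $x\in X^{(k)}$, the sequence $\pi P^ix$ converges to a point $\Phi(x)\in\COB$. Each compact set is mapped by $\Phi$ into some $\COB_\epsilon$. There are $C,\theta>0$, independent of $o$, such that
\begin{equation}\label{close}
\omega(x,P^ix)\leq Ce^{-ah(x)},\qquad \omega(x,\Phi x)\leq Ce^{-ah(x)},
\end{equation}
and, whenever $\mathrm{dist}(x,x')\leq1$,
\begin{equation}\label{holder}
\omega(\Phi x,\Phi x')\leq Ce^{-ah(x)}\,\mathrm{dist}(x,x')^\theta.
\end{equation}
In particular $\Phi$ is continuous.
\end{corollary}

Proof: The orbit of $x$ has bounded steps, and $h$ increases by at least $1$ at each step. So (T3) applies to $x_0,x,Px,P^2x,\dots$, with $N$ bounded as $x$ ranges over a compact set. We have $\omega(P^ix,P^{i+1}x)\leq Ce^{-a(h(x)+i)}$, and summing gives \eqref{close}.

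If $\mathrm{dist}(x,x')\leq L^{-i}$, then $P^ix$ and $P^ix'$ are within distance $1$. Since $\Phi=\Phi\circ P^i$, \eqref{close} gives $\omega(\Phi x,\Phi x')\leq Ce^{-a(h(x)+i)}$. This proves \eqref{holder} with $\theta=a/\log L$. $\Box$

\section{Contracting Hilbert Metrics along Cobounded Rays}

We now convert \eqref{holder} into an estimate for $d_{PL}$. We have no control over the singularities of the foliations $\Phi(x)$, so we need a contraction estimate that is insensitive to them. The next proposition is a boundary version of the main theorem of \cite{Fr}, for rays that stay in the thick part. We include a direct proof, which like Frankel's uses Hilbert metrics.

\begin{proposition}\label{hilbert}
For each $\epsilon>0$ there are $C,\beta>0$ such that $d_{PL}(\lambda,\mu)\leq C\,\omega(\lambda,\mu)^\beta$ for all $\lambda,\mu\in\COB_\epsilon$. Here $o=\pi x_0$.
\end{proposition}

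When the four intersection numbers below are positive, put
$$[\mu,\nu;\alpha,\alpha']=\log\frac{i(\mu,\alpha)\,i(\nu,\alpha')}{i(\nu,\alpha)\,i(\mu,\alpha')},\qquad
d_V(\mu,\nu)=\sup_{\alpha,\alpha'\in V}[\mu,\nu;\alpha,\alpha'].$$
Thus $d_V(\mu,\nu)$ is the Hilbert distance between $i(\mu,\cdot)$ and $i(\nu,\cdot)$ in the cone of positive functions on $V\subset\PML$. It satisfies $d_{\phi V}(\phi\mu,\phi\nu)=d_V(\mu,\nu)$ for $\phi\in G$.

\begin{lemma}\label{compare}
Let $\Omega$ be a compact set of pairs of distinct points of $\UE$. For all sufficiently small $s>0$ there is $C$ such that the following holds. If $(\lambda,\zeta)\in\Omega$, and $U,V$ are the $d_{PL}$-balls of radius $s$ about $\lambda,\zeta$, then
$$d_{PL}(\mu,\nu)\leq C\,d_V(\mu,\nu),\qquad d_{V'}(\mu,\nu)\leq C\,\mathrm{diam}(V')\,d_{PL}(\mu,\nu)$$
for all $\mu,\nu\in U$ and all nonempty $V'\subset V$.
\end{lemma}

Proof: Only finitely many maximal laminations contain $\bar\lambda$. Fine train track neighborhoods of these together carry a neighborhood of $\lambda$ in $\PML$. The same holds for $\zeta$. If the tracks are fine enough, each track for $\lambda$ hits each track for $\zeta$ efficiently, so intersection number is bilinear in the weights \cite{PH}.

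Hence there are neighborhoods of $\lambda$ and $\zeta$, each covered by finitely many PL cells, such that $\log i$ is smooth with bounded second derivatives on each product of cells. Join $\mu$ to $\nu$, and $\alpha$ to $\alpha'$, by shortest paths. The quantity $[\mu,\nu;\alpha,\alpha']$ is the integral of a mixed derivative of $\log i$ over the product of these paths. It is therefore at most $C\,d_{PL}(\mu,\nu)\,d_{PL}(\alpha,\alpha')$. By compactness of $\Omega$, the choices of $s$ and $C$ can be made uniform. This proves the second inequality.

There is a finite set $Q$ of curves whose intersection numbers embed $\ML$ piecewise linearly in $\rr^Q$ \cite{FLP,PH}. The induced embedding of $\PML$ in a simplex is bi-Lipschitz. Attracting points of pseudo-Anosov elements of $G$ are dense in $\PML$, so there are finitely many translates of $Q$ such that every ball of radius $s$ contains one of them. The Hilbert metric of an open simplex dominates a multiple of its Euclidean metric, and the first inequality follows. $\Box$

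Proof of Proposition \ref{hilbert}: Fix two distinct cobounded laminations. One of them, $\zeta$, has $(\lambda|\zeta)_o$ bounded independently of $\lambda$. By (T3), $r_\zeta\cup r_\lambda$ projects to a uniform quasigeodesic. For $j\geq0$ choose $\phi_j\in G$ with $\phi_jx_0$ within bounded distance of $r_\lambda(j)$, and with $\phi_0=1$.

By (T3), the points $\lambda_j=\phi_j^{-1}\lambda$ and $\zeta_j=\phi_j^{-1}\zeta$ lie in a fixed $\COB_{\epsilon'}$, and their Gromov product is bounded. So the pairs $(\lambda_j,\zeta_j)$ lie in a compact set $\Omega$ as in Lemma \ref{compare}, depending only on $\epsilon$. Let $U_j,V_j$ be the corresponding balls. By (T2) we may take $s$ so small that $(\bar\nu|\bar\alpha)_o$ is uniformly bounded for $\nu\in U_j$ and $\alpha\in V_j$.

Consider the word $\psi=\phi_j^{-1}\phi_{j+m}$. By hyperbolicity, for $\nu\in U_{j+m}$ and $\alpha\in V_j$, the products
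$$(\psi\bar\nu\,|\,\lambda_j)_o\qquad\text{and}\qquad(\psi^{-1}\bar\alpha\,|\,\zeta_{j+m})_o$$
tend to infinity with $m$, uniformly in all the other data. Let $C$ be the constant of Lemma \ref{compare}. By (T2), unique ergodicity and compactness of $\COB_{\epsilon'}$, we can fix $m=m(\epsilon)$ such that
$$\psi U_{j+m}\subset U_j,\qquad \psi^{-1}V_j\subset V_{j+m},\qquad \mathrm{diam}(\psi^{-1}V_j)\leq\frac1{2C^2}.$$
For $\nu,\nu'\in U_{j+m}$ we obtain
$$d_{PL}(\psi\nu,\psi\nu')\leq C\,d_{V_j}(\psi\nu,\psi\nu')=C\,d_{\psi^{-1}V_j}(\nu,\nu')\leq\tfrac12\,d_{PL}(\nu,\nu').$$

Finally, by (T2) again, there is $C'=C'(\epsilon)$ such that $(\lambda|\mu)_o\geq C'(\ell m+1)$ implies $\phi_{\ell m}^{-1}\mu\in U_{\ell m}$. Applying the contraction $\ell$ times then gives $d_{PL}(\lambda,\mu)\leq2^{-\ell}s$. $\Box$

\section{Extending Maps over Disks}

Take $k=n$ and $o=\pi x_0$. Let $F:K\to\T$ be a continuous map from a locally finite complex of dimension at most $n$. After subdividing $K$, choose a simplicial approximation $F':K\to X^{(n)}$ of $\rho\circ F$. The projections of $F$ and $F'$ are uniformly close. So by Corollary \ref{limit}, the continuous map $F^\sharp=\Phi\circ F':K\to\COB$ satisfies
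\begin{equation}\label{sharp}
\omega(F(z),F^\sharp(z))\leq Ce^{-ah(F(z))}.
\end{equation}
The first part of Theorem \ref{main} follows from a stronger, quantitative statement.

\begin{theorem}\label{final}
There is a constant $C$ such that, for $0\leq j\leq n-1$, every continuous map $f:\Sp^j\to\UE$ has a continuous extension $\hat f$ over $\Di^{j+1}$ that sends the open disk into $\COB$ and satisfies
$$\mathrm{diam}_\omega\,\hat f(\Di^{j+1})\leq C\,\mathrm{diam}_\omega\,f(\Sp^j).$$
\end{theorem}

Proof: We may assume $\eta=\mathrm{diam}_\omega f(\Sp^j)$ is positive. For each $u$ we have $h(r_{f(u)}(t))\to\infty$. This quantity is nondecreasing in $t$ and continuous in $u$, both up to a uniform additive error. By compactness the divergence is uniform in $u$. By (T1) and (T2), it follows that $\omega(r_{f(u)}(t),f(u))\to0$ uniformly.

Choose $t_0$ such that this last quantity is at most $\eta$ for $t\geq t_0$. Regard the open disk as a closed disk with a collar $\Sp^j\times[t_0,\infty)$ attached. Define $F(u,t)=r_{f(u)}(t)$ on the collar, and extend $F$ over the closed disk by coning. Its image is within $\omega$-distance $C\eta$ of $f(\Sp^j)$.

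Let $\hat f$ be $F^\sharp$ on the open disk and $f$ on the boundary. By \eqref{sharp}, $F^\sharp(u,t)\to f(u)$ uniformly as $t\to\infty$, so $\hat f$ is continuous. The diameter bound also follows from \eqref{sharp}. $\Box$

Proof of Theorem \ref{main}: Part (1) is immediate from Theorem \ref{final}, since $\omega$ induces the topology of $\UE$.

For part (2), let $f:\Sp^j\to\COB_\epsilon$. This time define $F(tu)=r_{f(u)}(t)$ on all of $\rr^{j+1}$. As above, $F^\sharp$ extends $f$ continuously. The point $F^\sharp(tu)$ is the limit of the projection of the sequence
$$x_0,\ \rho r_{f(u)}(1),\ \dots,\ \rho r_{f(u)}(\lfloor t\rfloor),\ F'(tu),\ PF'(tu),\ P^2F'(tu),\ \dots$$
Its steps are bounded in terms of $\epsilon$, because $G$ acts cocompactly on the $\epsilon$-thick part. The function $h$ grows at a definite linear rate along the first portion by (T3), and along the second by Proposition \ref{push}. So the sequence satisfies the hypothesis of (T3) with $N=N(\epsilon)$. Hence $F^\sharp$ takes values in $\COB_{\epsilon'}$, where $\epsilon'$ depends only on $\epsilon$. We may take $\epsilon'\leq\epsilon$.

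When $j=0$ we can take for $F':\rr\to X^{(1)}$ a Lipschitz edge path at bounded distance from the two rays. Then $h(F'(t))\geq|t|/N-N$. By \eqref{holder} there is $b>0$ such that
$$\omega(F^\sharp(t),F^\sharp(t'))\leq Ce^{-bt}\min\{1,t'-t\}^\theta\qquad\text{for }0\leq t\leq t',$$
and similarly for negative times. So $F^\sharp$ is H\"older for $\omega$ in the parameter $\tanh t\in[-1,1]$. By Proposition \ref{hilbert} it is H\"older for $d_{PL}$.

For part (3), let $f:K\to\EL$ and $\eta>0$ be given. Subdivide $K$ so that the images of simplices have $\omega$-diameter at most $\eta$. Send each vertex $v$ to a point of $\T$ within $\omega$-distance $\eta$ of $f(v)$, and extend over the skeleta by coning. The resulting map $F$ satisfies $\omega(F,f)\leq C\eta$. Hence $\omega(F^\sharp,f)\leq C\eta$ by \eqref{sharp}. Since $K$ is compact and $F'$ is simplicial, Corollary \ref{limit} and Proposition \ref{hilbert} show that $F^\sharp$ is a H\"older map into some $\COB_\epsilon$. $\Box$

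\section{Two Applications}

The \emph{Morse boundary} of a finitely generated group is the space of asymptotic classes of Morse geodesic rays. It is topologized as the direct limit of the compact sets obtained by fixing a Morse gauge \cite{Co}.

\begin{theorem}
The Morse boundary of the mapping class group of $S$ is $(n-1)$-connected. In particular it is path connected whenever $3g+p\geq5$, and simply connected whenever $3g+p\geq6$.
\end{theorem}

Proof: A geodesic ray in the mapping class group is Morse if and only if it projects to a quasigeodesic in $\C$, and the constants on either side control those on the other \cite{DT,ABD}. By (T3), each of the compact sets above embeds in some $\COB_\epsilon$, and each $\COB_\epsilon$ lies in the image of one of them. So the Morse boundary is the direct limit of the compact sets $\COB_{1/m}$. A sphere in this direct limit lies in one $\COB_{1/m}$, and Theorem \ref{main}(2) applies. $\Box$

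\begin{theorem}
For all sufficiently small $\epsilon$, the covering dimension of $\COB_\epsilon$ is at least $n$. If $g=0$, it equals $n$, and no set between $\COB$ and $\UE$ is $n$-connected.
\end{theorem}

Proof: Suppose every $\COB_\epsilon$ has dimension less than $n$. We claim that $(F_k)$ then implies $(F_{k+1})$ for each $k\geq n$.

Let $A$ be as in the definition of $(F_{k+1})$, and let $f:\Sp^k\to X$ satisfy $d(\pi f,A)>c$. After a bounded homotopy, $f$ takes values in $X^{(k)}$. Construct $P$ and $\Phi$ for a base curve $o\in A$. For a large uniform constant $C_1$, put
$$W=\{y\in\T:\ \omega(y,f(u))\leq C_1e^{-ah(f(u))}\text{ for some }u\}.$$
For $y\in W$, a geodesic from $o$ to $\pi y$ passes uniformly close to some $\pi f(u)$. By quasiconvexity, $d(\pi y,A)>c-C_2$, where $C_2$ does not depend on $f$ or $c$. By \eqref{close}, Teichm\"uller geodesics give a homotopy in $W$ from $f$ to $P^mf$, for every $m$.

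The compact set $Z=\Phi f(\Sp^k)$ lies in some $\COB_\epsilon$. So for each $\eta>0$ it has a finite open cover of $\omega$-mesh at most $\eta$ whose nerve $K$ has dimension less than $k$. Let $\psi:Z\to K$ be given by a partition of unity. Send each vertex of $K$ to a point of $\T$ within $\omega$-distance $\eta$ of the corresponding open set. Extend by coning to a map $\chi:K\to\T$.

For large $m$, both $\chi\psi\Phi f$ and $P^mf$ are within $\omega$-distance $C\eta$ of $\Phi f$. If $\eta$ is small enough, the geodesic homotopy between them lies in $W$, and so does $\chi(K)$. The cone on $K$ has dimension at most $k$. If $c$ is large in terms of $\kappa$ and $R$, we can therefore apply $(F_k)$ to each skeleton in turn, and extend $\rho\chi$ over this cone at distance more than $R$ from $A$. Composing the earlier homotopies with $\rho$, we obtain the required extension of $f$. This proves the claim.

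It follows that $(F_k)$ holds for $k=\dim X$, so Proposition \ref{push} gives a map $P:X\to X$. It has bounded displacement, so it is properly homotopic to the identity. But the image of $P^m$ misses any given compact set once $m$ is large. Hence $H^*_c(X)=0$. This is impossible, because $X/G$ is a finite $K(G,1)$, and so $H^*_c(X)=H^*(G;\mathbb ZG)$ is nonzero in degree $\mathrm{cd}\,G$ \cite[VIII.6--7]{Br}. This proves the lower bound.

Now let $g=0$. By \cite{G2}, $\EL$ is the $n$-dimensional N\"obeling space, so $\dim\COB_\epsilon\leq n$. This space contains an embedded $n$-sphere, and it retracts onto that sphere because it has dimension $n$ \cite[Chapter VI]{HW}. By Theorem \ref{main}(3), there is a map $\Sp^n\to\COB$ whose composition with the retraction has degree one. This map is essential in $\EL$, and hence in every set between $\COB$ and $\UE$. $\Box$

\end{document}
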